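# Global regularity or collapse for the two-dimensional Euler–beam system with vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study an ideal fluid with arbitrary vorticity in a periodic channel whose upper wall is an undamped elastic beam. We prove that smooth solutions of any size stay smooth unless the beam touches the bottom, and that contact does occur in finite time for an explicit open set of data. We also find the sharp energy threshold. If the mean depth is $\bar h$, every solution with energy below $45\bar h^2/\pi^3$ is global, and this constant cannot be increased.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, $\Omega_h=\{(x,y):x\in\mathbb T,\ 0<y<h(x)\}$ and $N=(-h_x,1)$. Fix a fluid density $\rho>0$. The Euler–beam system is

$$
\begin{aligned}
&u_t+u\cdot\nabla u+\nabla p=0,\quad \operatorname{div}u=0 &&\text{in }\Omega_{h(t)},\\
&u_2=0&&\text{on }y=0,\\
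&h_t=u\cdot N,\qquad h_{tt}+h_{xxxx}=\rho p&&\text{on }y=h.
\end{aligned}\tag{1.1}
$$

Up to scaling, this is the planar case of the Euler–plate system of Kukavica and Tuffaha [KT].

An *admissible datum* is a smooth $h_0>0$ together with a divergence-free $u_0\in C^\infty(\overline{\Omega_{h_0}})$ tangent to the bottom. The initial beam velocity is then $u_0\cdot N$. A *smooth solution* has $h>0$ and is $C^\infty$ in all variables up to the boundary.

Write $\langle f\rangle$ for the mean over $\mathbb T$. The vorticity $\omega=\partial_xu_2-\partial_yu_1$ is transported, so its $L^q$ norms are conserved. So are

$$
\bar h=\langle h\rangle,\qquad \kappa=\langle u_1(\cdot,0)\rangle,\qquad
E=\frac12\int_{\mathbb T}(h_t^2+h_{xx}^2)+\frac\rho2\iint_{\Omega_h}|u|^2 .
$$

### Previous results

With vorticity, the known theory is local in time. Local existence and uniqueness are due to Kukavica and Tuffaha [KT]; see also [AyKT]. Ingimarson, Kukavica and Tuffaha [IKT] proved a Beale–Kato–Majda criterion under assumptions on the coefficients describing the geometry.

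The known global results concern irrotational flow of infinite depth. Alazard, Kukavica and Tuffaha [AKT] constructed global periodic weak solutions. Alazard, Shao and Yang [ASY] proved global well-posedness and propagation of regularity on the line. Wang and Yang [WY] treated a damped beam on the line.

For a viscous fluid with no-slip conditions in a periodic channel, contact never occurs. Grandmont and Hillairet [GH] proved this for a damped beam. Liu [L] recently proved it for an undamped beam, after Schwarzacher and Su [SS] had established regularity up to contact. In a remark following his main theorems, Liu asks whether his distance estimate can hold without fluid viscosity. Finite-time contact has been shown for weak solutions of a viscous problem with Navier slip, structural damping, and prescribed pressure and flux data [TW].

### New results

Set $E_*=45\bar h^2/\pi^3$.

**Theorem 1 (contact is the only singularity).** Every admissible datum generates a unique maximal smooth solution of (1.1) on an interval $[0,T_*)$. If $T_*<\infty$, then $h(t)$ converges in $C^1(\mathbb T)$, as $t\uparrow T_*$, to a function whose minimum is $0$.

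**Theorem 2 (contact occurs).** Let $\ell=\bar h(1+\sqrt{E/E_*})$. If an admissible datum satisfies

$$
2E+3\ell\sqrt{2\rho E}\,\|\omega_0\|_{L^2}<\frac{2\pi}{3}\rho\bar h\kappa^2,\tag{1.2}
$$

then $T_*<\infty$, and the beam touches the bottom at time $T_*$.

For example, (1.2) holds if $h_0=1+\frac{24}{25}\cos x$, the beam starts at rest, $\omega_0=0$ and $\rho\kappa^2\ge9$. Thus Liu's question has a negative answer.

**Theorem 3 (sharp threshold).** Fix any $\rho,\bar h>0$.

(a) If $E<E_*$, the solution is global and $h\ge\bar h(1-\sqrt{E/E_*})$ for all time.

(b) For every $\varepsilon>0$ there is an admissible datum with $E<E_*+\varepsilon$ for which the beam touches the bottom in finite time.

Part (a) imposes no bound on the vorticity or on any higher norm. We do not decide the case $E=E_*$, and we do not treat rough data or infinite depth.

### Method

The key idea of [KT] is that the inertia of the plate turns the pressure problem into a coercive Robin problem. The pressure is then one derivative smoother than the bending force. We prove a version of this gain whose constants depend only on the energy and the gap (Lemma 3).

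This makes the beam equation a semilinear Schrödinger equation, a viewpoint introduced for potential flows in [ASY]. Working with the pressure instead of a potential, we obtain a forcing that is linear in a Strichartz norm and involves the vorticity only through $\|\omega\|_{L^\infty}$. The classical argument of Wolibner and Yudovich then controls the fluid.

Collapse follows from a virial identity, in the tradition of Levine and Glassey. As in the estimates of [KT], the boundary pressure cancels between the beam and the fluid. Related virial and flux identities for potential flows appear in [AZ] and [AKT].

## 2. Notation and standard tools

The norm $\|\cdot\|_p$ is that of $L^p(\mathbb T)$. For a function on $\Omega_h$, it refers to the trace on $y=h(x)$. Norms over the fluid domain are marked explicitly. We put $f^\circ=f-\langle f\rangle$.

The Fourier multipliers $\partial^{-1}$, $|D|^{-1}$, $\mathsf H$, $\mathsf H_d$ and $\Lambda$ vanish at $n=0$. For $n\ne0$ their symbols are, respectively,

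$$
\frac1{in},\qquad \frac1{|n|},\qquad -i\operatorname{sgn}n,\qquad -i\coth(nd),\qquad \frac{n^4}{1+\rho/|n|}.
$$

All constants may depend on $\rho$.

We use the $L^p$ and Hölder boundedness of $\mathsf H$ and the smoothness up to the boundary of conformal maps between smooth domains. We also use the $L^q$ and Schauder estimates for the Laplacian on a flat periodic strip, where the Dirichlet $W^{2,q}$ constant is $O(q)$ for $q\geq2$. Three further facts are needed.

**(F1)** [Z1] If $\vartheta$ is real, $\|\vartheta\|_\infty\le a$ and $0<pa<\pi/2$, then $\int e^{p|\mathsf H\vartheta|}\le4\pi/\cos(pa)$.

**(F2)** [CM, FS] A bilinear Fourier multiplier whose symbol is smooth on $\mathbb R^2\setminus\{0\}$ and homogeneous of degree $0$ maps $L^2(\mathbb T)\times L^4(\mathbb T)$ boundedly to $L^{4/3}(\mathbb T)$.

**(F3)** [Z2] $\|e^{it\partial_x^2}f\|_{L^4([0,1]\times\mathbb T)}\le C\|f\|_2$.

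Let $A$ have symbol $n^2-\rho|n|/2$. On positive frequencies, and separately on negative frequencies, $e^{itA}$ is a free Schrödinger flow followed by a translation. So (F3) holds for $e^{itA}$. Duality and the Christ–Kiselev lemma [CK] then give, on any interval $[t_0,t_0+\tau]$ with $\tau\le1$,

$$
\|U\|_{L^\infty_tL^2_x}+\|U\|_{L^4_{t,x}}\le C\big(\|U(t_0)\|_2+\|U_t-iAU\|_{L^{4/3}_{t,x}}\big).\tag{2.1}
$$

## 3. The Robin problem at the energy level

In Sections 3 and 4, $h$ is smooth and satisfies

$$
\|h\|_{H^2}\le M,\qquad h\ge1/M.\tag{3.1}
$$

We write $C_M$ for constants depending on $M$. For $s\ge1$, let $r(s)=\max(3,\lceil s+1\rceil)$. We write $C_s$ for constants depending on $s$, $M$ and a bound for $\|h\|_{H^{r(s)}}$.

### 3.1 Conformal coordinates

Let $Z$ map the strip $\Sigma=\{\alpha+i\beta:\alpha\in\mathbb T,\ 0<\beta<d\}$ conformally onto $\Omega_h$, bottom to bottom, with $Z(0)=0$ and $Z-\mathrm{id}$ periodic. Write

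$$Z(\alpha+id)=X(\alpha)+ih(X(\alpha)),\qquad Y=X^{-1}.$$

If $f$ is periodic, holomorphic in $\Sigma$ and real on $\beta=0$, its Fourier series shows that, on $\beta=d$,

$$
\langle\operatorname{Im}f\rangle=0,\qquad \operatorname{Re}f=\langle\operatorname{Re}f\rangle+\mathsf H_d\operatorname{Im}f.\tag{3.2}
$$

**Lemma 1.** The quantities $d^{\pm1}$, $|Z'|^{\pm1}$, $(X')^{\pm1}$, $\|Y''\|_2$ and $\|Z''\|_{L^4(\Sigma)}$ are at most $C_M$, and

$$\|Z''(\cdot+id)\|_p\le C_{M,p}\|h''\|_p\qquad(1<p<\infty).$$

For an integer $r\ge3$, the $H^r$ norms of $X-\mathrm{id}$ and $Y-\mathrm{id}$, and the $C^{r-1/2}(\overline\Sigma)$ norm of $Z-\mathrm{id}$, are bounded in terms of $M$ and $\|h\|_{H^r}$.

*Proof.* Applying (3.2) to $Z-\mathrm{id}$ gives $d=\langle h\circ X\rangle$. This bounds $d^{\pm1}$, so $\mathsf H_d-\mathsf H$ is smoothing with uniform bounds.

On the bottom $Z'>0$, and on the top $Z'=X'(1+ih'\circ X)$. Hence $\operatorname{Re}Z'>0$ in $\Sigma$, and (3.2) applies to $\log Z'$. On the top,

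$$
\log Z'=c+(\mathsf H_d+i)\vartheta,\qquad \vartheta=\arctan(h'\circ X),\qquad X'=e^{c+\mathsf H_d\vartheta}\cos\vartheta.\tag{3.3}
$$

Since $\|\vartheta\|_\infty\le\arctan C_M<\pi/2$, (F1) bounds $e^{\mathsf H_d\vartheta}$ in $L^p$ for some $p=p(M)>1$. By Jensen's inequality its mean is at least $1$. Because $\langle X'\rangle=1$, we obtain $|c|\le C_M$ and $\|X'\|_p\le C_M$.

Therefore $X$, and then $\vartheta$, is bounded in a Hölder space, so $\mathsf H_d\vartheta$ is bounded. Reflection across the bottom and the maximum principle bound $\log|Z'|$ in $\Sigma$. In particular $X$ is uniformly bi-Lipschitz.

Differentiating (3.3) gives the $L^p$ bound for $Z''$ on the top, and hence the bound for $Y''$. The case $p=2$ bounds the holomorphic function $Z''$ in $H^{1/2}(\Sigma)\subset L^4(\Sigma)$.

Finally, if $X-\mathrm{id}$ is bounded in $H^j$ with $2\le j\le r-1$, then so is $\vartheta$. By (3.3), the trace of $Z-\mathrm{id}$ is then bounded in $H^{j+1}$. Induction, the chain rule and Schauder estimates finish the proof. ∎

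### 3.2 The Neumann-to-Dirichlet operator

For $g$ on $\mathbb T$, let $Kg$ be the mean-zero top trace of a solution of

$$\Delta\phi=0,\qquad \phi_y|_{y=0}=0,\qquad N\cdot\nabla\phi|_{y=h}=g^\circ.$$

Then $\int gKg=\iint|\nabla\phi|^2\ge0$. The harmonic conjugate of $\phi$ is constant on the bottom, and its top trace has derivative $-g^\circ$. By (3.2),

$$
Kg=-(\mathcal H\partial^{-1}g)^\circ,\qquad \mathcal Hf:=(\mathsf H_d(f\circ X))\circ Y.\tag{3.4}
$$

By Lemma 1, $K$ maps $H^{-1}\to L^2$ and $L^{4/3}\to W^{1,4/3}$ with norm at most $C_M$. It maps $H^{\sigma-1}\to H^\sigma$ with norm at most $C_s$ for $0\le\sigma\le r(s)$.

With $R=\mathcal H-\mathsf H$, formula (3.4) reads

$$Kg=|D|^{-1}g-(R\partial^{-1}g)^\circ.\tag{3.5}$$

**Lemma 2.** We have $\|Rf\|_{W^{1,4/3}}\le C_M\|f\|_4$, and $\|Rf\|_{H^s}\le C_s\|f\|_{H^{s-1}}$ for $s\ge1$.

*Proof.* We may take $f$ real. The contribution of $\mathsf H_d-\mathsf H$ satisfies both bounds by Lemma 1. Changing variables in the cotangent kernel of $\mathsf H$, we find that the remaining part is

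$$
R_0f(x)=-\frac1\pi\int\partial_{x'}L(x,x')f(x')\,dx',\qquad L=\log|\Theta|,\qquad
\Theta=\frac{\varphi(x)-\varphi(x')}{e^{ix}-e^{ix'}},
$$

where $\varphi=e^{iY}$. Here $|\Theta|^{\pm1}\le C_M$ and $\|\varphi\|_{H^2}\le C_M$.

*The $H^s$ bound.* The quotient $(e^{ikx}-e^{ikx'})/(e^{ix}-e^{ix'})$ is a sum of $|k|$ monomials $\pm e^{i(jx+lx')}$ with $j+l=k-1$ and $|j|,|l|\le|k|$. Hence, with $r=r(s)$,

$$\|\Theta\|_{H^{r-1/2}(\mathbb T^2)}\le C\|\varphi\|_{H^r}.$$

Since $r-\frac12>1$, composition gives $\|L\|_{H^{r-1/2}}\le C_s$.

Put $\nu=\max(0,2-s)$, so that $s+\nu\le r-\frac12$ and $1-\nu\le s-1$. Cauchy–Schwarz in Fourier variables gives $\|R_0f\|_{H^s}\le C\|L\|_{H^{s+\nu}}\|f\|_{H^{1-\nu}}$, as required.

*The $W^{1,4/3}$ bound.* Let $\delta=|x-x'|\le\pi$, and let $m=1+\mathcal M\varphi''$, where $\mathcal M$ is the maximal function. Then $\|m\|_2\le C_M$.

The function $\Theta$ is a fixed smooth function times $\int_0^1\varphi'(x'+\tau(x-x'))\,d\tau$. After an integration by parts in $\tau$, the mixed derivative of this integral equals

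$$-\frac1{x-x'}\int_0^1(1-2\tau)\varphi''(x'+\tau(x-x'))\,d\tau.$$

Consequently

$$
|\nabla\Theta|\lesssim\min(m(x),\delta^{-1/2}),\qquad
|\partial_x\partial_{x'}\Theta|\lesssim\frac{m(x)}\delta,\qquad
|\Theta(x,x')-\Theta(x,x)|\lesssim\delta^{1/2}.
$$

Since $\delta^{-1/2}\in L^{4/3}(dx')$, we get $\|R_0f\|_\infty\lesssim\|f\|_4$. Moreover,

$$
\partial_x\partial_{x'}L=\operatorname{Re}\frac{\partial_x\partial_{x'}\Theta}{\Theta(x,x)}+O\big(m(x)\delta^{-1/2}\big).
$$

The error contributes at most $C_Mm(x)\|f\|_4$ to $|\partial_xR_0f|$, which is acceptable.

It remains to bound $\partial_x\int\Theta f'\,dx'$ in $L^{4/3}$. Let $P_+$ and $P_-$ project onto frequencies $>0$ and $\le0$. The monomial expansion gives

$$
\int\Theta f'\,dx'=2\pi e^{-ix}\big[P_+(\varphi P_-f')-P_-(\varphi P_+f')\big].
$$

In both terms, the frequency $k$ of $\varphi$ and the frequency $n$ of $f$ satisfy $0<|n|\le|k|$. Choose $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$. Up to the projections, each term in the bracket is a bilinear multiplier applied to $(\varphi',f)$, with symbol $\chi(n/k)\,n/k$. Its derivative is a bilinear multiplier applied to $(\varphi'',f)$, with symbol $\chi(n/k)\,n(k+n)/k^2$. Now apply (F2). ∎

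### 3.3 The Robin gain

**Lemma 3.** Let $\eta$ and $G$ be smooth, with $\langle G\rangle=0$. There is a unique smooth mean-zero $a$ such that

$$(1+\rho K)a+\eta_{xxxx}=G.$$

It satisfies

$$\|a+\Lambda\eta\|_{W^{1,4/3}}\le C_M\big(\|\eta_{xxx}\|_4+\|G\|_{W^{1,4/3}}\big),\tag{3.6}$$

$$\|a+\Lambda\eta\|_{H^s}\le C_s\big(\|\eta^\circ\|_{H^{s+2}}+\|G\|_{H^s}\big)\qquad(s\ge1).\tag{3.7}$$

*Proof.* Existence, uniqueness and smoothness hold because $K\ge0$ and $K$ gains one derivative.

Put $g=G-\eta_{xxxx}$ and $k=Ka$. The harmonic extension of $k$ solves the Robin problem $N\cdot\nabla\phi+\rho\phi=g$; equivalently, $(1+\rho K)k=Kg$. Positivity gives

$$\|k\|_2\le\|Kg\|_2\le C_M\|g\|_{H^{-1}}.$$

From $a=g-\rho Ka$ we deduce

$$\|\partial^{-1}a\|_4\le C_M(\|\eta_{xxx}\|_4+\|G\|_2),\qquad \|a\|_{H^{s-2}}\le C_s\|g\|_{H^{s-2}}.$$

For $s>2$, the second bound follows by iterating the one-derivative gain of $K$. Finally, (3.5) gives

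$$a+\Lambda\eta=(1+\rho|D|^{-1})^{-1}\big[G+\rho(R\partial^{-1}a)^\circ\big].$$

The multiplier in front is the identity plus convolution with an $L^2$ function, so it is bounded on the spaces in question. Lemma 2 completes the proof. ∎

## 4. The forcing on the beam

### 4.1 Reformulation

Let $(V,B)$ and $P$ be the top traces of $u$ and $p$. The kinematic condition says that $B=(\partial_t+V\partial_x)h$. Applying $\partial_t+V\partial_x$ again gives

$$
(u_t+u\cdot\nabla u)\cdot N=h_{tt}+b,\qquad b:=2Vh_{tx}+V^2h_{xx}.
$$

Hence the pressure satisfies

$$
-\Delta p=Q(u):=\partial_iu_j\,\partial_ju_i,\qquad p_y|_{y=0}=0,\qquad N\cdot\nabla p|_{y=h}=-h_{tt}-b.\tag{4.1}
$$

Let $\Pi f$ be the mean-zero top trace of a solution of

$$-\Delta\phi=f,\qquad \phi_y|_{y=0}=0,\qquad N\cdot\nabla\phi|_{y=h}=c:=-\frac1{2\pi}\iint f.$$

In $\Sigma$ this is a flat Neumann problem, with source $|Z'|^2f\circ Z$ and top datum $cX'$. Lemma 1, elliptic regularity and the trace theorem give

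$$
\begin{aligned}
\|\Pi f\|_{H^1}&\le C_M\|f\|_{L^2(\Omega_h)},\\
\|\Pi f\|_{H^{5/3}}&\le C_{5/3}\|f\|_{L^{7/2}(\Omega_h)},\\
\|\Pi f\|_{H^s}&\le C_s\|f\|_{C^{s-11/6}(\Omega_h)}\qquad(s\in\tfrac13\mathbb Z,\ s\ge2).
\end{aligned}\tag{4.2}
$$

The last two bounds use the embeddings $W^{12/7,7/2}(\mathbb T)\subset H^{5/3}$ and $C^{s+1/6}(\mathbb T)\subset H^s$.

The beam equation implies $\langle P\rangle=0$. By (4.1), it therefore becomes

$$
(1+\rho K)h_{tt}+h_{xxxx}=\rho F,\qquad F:=\Pi Q(u)-Kb.\tag{4.3}
$$

For the rest of this section, $\kappa$ is fixed and $(h,h_t,\omega)$ is any smooth triple satisfying (3.1) and $\langle h_t\rangle=0$. It determines a unique divergence-free field $u$ that is tangent to the bottom and has curl $\omega$, top flux $h_t$ and bottom mean $\kappa$. We write $u=v+w$, where:

* $v=\nabla\phi$, with $\phi$ periodic and harmonic, $\phi_y|_{y=0}=0$ and $N\cdot\nabla\phi=h_t$;
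* $w=(\psi_y,-\psi_x)$, with $-\Delta\psi=\omega$, $\psi$ constant on each boundary component, and $\langle\psi_y(\cdot,0)\rangle=\kappa$.

The triple thus determines $F$. Let $a$ solve $(1+\rho K)a+h_{xxxx}=\rho F$, and define

$$\mathcal F(h,h_t,\omega)=a+\Lambda h.$$

Equation (4.3) is equivalent to

$$h_{tt}+\Lambda h=\mathcal F.\tag{4.4}$$

Put $\varpi(x,\xi)=\omega(x,\xi h(x))$ on $\mathbb T\times[0,1]$, and define

$$
S=1+\|h_{tx}\|_4+\|h_{xxx}\|_4,\qquad
\mathcal B_s=\|h_t+i\Lambda^{1/2}h\|_{H^s},\qquad
\mathcal N_s=\mathcal B_s+\|\varpi\|_{C^{s-3/2}}.
$$

Then $\mathcal B_s\simeq\|h_t\|_{H^s}+\|h^\circ\|_{H^{s+2}}$. Along solutions of (4.4),

$$\mathcal B_s(t)\le\mathcal B_s(0)+\int_0^t\|\mathcal F\|_{H^s}.\tag{4.5}$$

We use $\mathcal N_s$ only for $s\in\frac13\mathbb Z$ with $s\ge\frac53$. None of the Hölder exponents below is then an integer.

### 4.2 Estimates

In the next two lemmas, the constants in $\lesssim$ depend only on $M$, $\kappa$, $\|h_t\|_2$ and $\|\omega\|_{L^\infty}$.

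**Lemma 4.** We have

$$
\begin{gathered}
\|w\|_{L^\infty(\Omega_h)}+\|\nabla w\|_{L^4(\Omega_h)}+\|v\|_2\lesssim1,\\
\|v\|_8+\|h_{xx}\|_8\lesssim S^{3/10},\qquad
\|\nabla v\|_4+\|v\|_{W^{1,7}(\Omega_h)}\lesssim S.
\end{gathered}\tag{4.6}
$$

For $q\ge2$ and $s\in\frac13\mathbb Z$ with $s\geq\frac53$, we also have, on $\Omega_h$,

$$
\begin{gathered}
\|\nabla w\|_{L^q}\le C_{5/3}\,q\,(|\kappa|+\|\omega\|_{L^\infty}),\\
\|w\|_{C^{s-1/2}}\le C_s(|\kappa|+\|\omega\|_{C^{s-3/2}}),\qquad
\|v\|_{C^{s-1/2}}\le C_s\|h_t\|_{H^s}.
\end{gathered}\tag{4.7}
$$

*Proof.* The function $\tilde\psi=\psi\circ Z$ solves $-\Delta\tilde\psi=|Z'|^2\omega\circ Z$. It is the solution with zero Dirichlet data plus an affine function of $\beta$, whose slope is fixed by $\langle\tilde\psi_\beta(\cdot,0)\rangle=\kappa$. Furthermore,

$$|w|\circ Z\le C_M|\nabla\tilde\psi|,\qquad |\nabla w|\circ Z\le C_M\big(|\nabla^2\tilde\psi|+|Z''||\nabla\tilde\psi|\big).$$

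All the bounds for $w$ follow from the flat estimates and Lemma 1. The function $\phi\circ Z$ has Neumann datum $X'\,h_t\circ X$, which gives the Schauder bound for $v$.

The Gagliardo–Nirenberg inequality gives $\|h_t\|_8+\|h_{xx}\|_8\lesssim S^{3/10}$.

Let $g=v_1-iv_2$ and $W=(g\circ Z)Z'$. The function $W$ is holomorphic, real on the bottom and of mean zero. On the top, $\operatorname{Im}W=-X'\,h_t\circ X$. By (3.2) and Lemma 1, $\|v\|_p\lesssim\|h_t\|_p$ for $p=2,4,8$, and

$$\|W'(\cdot+id)\|_4\lesssim\|h_{tx}\|_4+\|h_{xx}\|_8\|h_t\|_8\lesssim S.$$

Since $g'\circ Z=(W'-WZ''/Z')/Z'^2$, we obtain $\|\nabla v\|_4\lesssim S$.

Finally, reflect $g\circ Z$ and $g'\circ Z$ to the strip $|\beta|<d$. At distance $\delta$ from its boundary, the Poisson operator maps $L^4$ to $L^7$ with norm $O(\delta^{-3/28})$. The seventh power of this norm is integrable in $\delta$, which proves the $W^{1,7}$ bound. ∎

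**Lemma 5.**

(a) $\|\mathcal F\|_{W^{1,4/3}}\lesssim S$.

(b) $\|\mathcal F\|_{H^{5/3}}\lesssim C_{5/3}\,S^2(1+\mathcal B_{5/3})$.

(c) For $s\in\frac13\mathbb Z$ with $s\ge2$, we have $\|\mathcal F\|_{H^s}\le\Gamma_s(1+\mathcal B_s)$. Here $\Gamma_s$ depends only on $s$, $M$, $\kappa$ and a bound for $\mathcal N_{s-1/3}$.

*Proof.* By Lemma 3 it suffices to prove these bounds for $F$.

(a) Since $v$ is a harmonic gradient, $\Delta(|v|^2/2)=Q(v)$, and $\partial_y|v|^2=0$ on the bottom. Therefore

$$
F=-\tfrac12\big(|v|^2|_{y=h}\big)^\circ+\Pi\big(Q(u)-Q(v)\big)+K\big(\tfrac12N\cdot\nabla|v|^2-b\big).
$$

By (4.6),

$$
\begin{aligned}
\big\||v|(|v|+|\nabla v|)\big\|_{4/3}&\le\|v\|_2(\|v\|_4+\|\nabla v\|_4)\lesssim S,\\
\|b\|_{4/3}&\le2\|V\|_2\|h_{tx}\|_4+\|V\|_2\|V\|_8\|h_{xx}\|_8\lesssim S,\\
\|Q(u)-Q(v)\|_{L^2(\Omega_h)}&\lesssim\|\nabla w\|_{L^4(\Omega_h)}\big(\|\nabla v\|_{L^4(\Omega_h)}+\|\nabla w\|_{L^4(\Omega_h)}\big)\lesssim S.
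\end{aligned}
$$

Now use (4.2) and the bound for $K:L^{4/3}\to W^{1,4/3}$.

(b) Lemma 4 gives $\|u\|_{W^{1,7}(\Omega_h)}\lesssim C_{5/3}S$. So $\|\Pi Q(u)\|_{H^{5/3}}\lesssim C_{5/3}S^2$ by (4.2). The trace theorem and $W^{6/7,7}(\mathbb T)\subset H^{2/3}$ give $\|V\|_{H^{2/3}}\lesssim C_{5/3}S$.

For $s>3/2$ the space $H^{s-1}(\mathbb T)$ is an algebra, so

$$\|Kb\|_{H^s}\le C_s(1+\|V\|_{H^{s-1}}^2)\,\mathcal B_s.\tag{4.8}$$

Take $s=5/3$.

(c) Since $r(s)\le s+\frac53$, the constant $C_s$ is controlled by $M$ and $\mathcal N_{s-1/3}$. By (4.7), so is $\|u\|_{C^{s-5/6}}$. This bounds $Q(u)$ in $C^{s-11/6}$ and $V$ in $H^{s-1}$. Apply (4.2) and (4.8). ∎

### 4.3 Vorticity transport

In the variables $(x,\xi)$, the vorticity equation is

$$
\varpi_t+\mathcal U\cdot\nabla\varpi=0,\qquad
\mathcal U=\Big(u_1,\ \frac{u_2-\xi(h_t+u_1h_x)}h\Big)\Big|_{y=\xi h}.\tag{4.9}
$$

The field $\mathcal U$ is tangent to $\xi=0$ and $\xi=1$. For $s\ge2$, (4.7) bounds it in $C^{s-5/6}$ in terms of $\mathcal N_{s-1/3}$. Since $s-\frac56>1$, its flow and inverse flow are bounded in the same space. Thus, on $[0,T]$,

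$$
\|\varpi(t)\|_{C^{s-3/2}}\le C\Big(s,T,M,\kappa,\sup_{[0,T]}\mathcal N_{s-1/3}\Big)\|\varpi(0)\|_{C^{s-3/2}}.\tag{4.10}
$$

The same bound holds for any scalar transported by $\mathcal U$.

## 5. Local theory

The local theorem in [KT] is stated for an initially flat plate. We need to restart from an arbitrary graph, so we give a proof.

**Proposition 6.** Every admissible datum generates a unique smooth solution on some interval $[0,T]$. The time $T$ is bounded below in terms of $\bar h$, $\kappa$, and upper bounds for $1/\min h_0$ and $\mathcal N_2(0)$.

*Proof. Existence.* Consider pairs

$$(h,\varpi)\in C^1([0,T];C^\infty(\mathbb T))\times C([0,T];C^\infty(\mathbb T\times[0,1]))$$

with $\langle h\rangle=\bar h$ and the prescribed initial values of $h,h_t,\varpi$. Let $\mathcal C$ be the closed convex set of such pairs satisfying

$$
\mathcal B_s(t)\le(1+\mathcal B_s(0))e^{2\Gamma_st},\qquad \|\varpi(t)\|_{C^{s-3/2}}\le L_s,\qquad s=2,\tfrac73,\tfrac83,\dots
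$$

Given such a pair, compute $\mathcal F$ and $\mathcal U$. Define $(h^\sharp,\varpi^\sharp)$ by solving, with the same initial values,

$$h^\sharp_{tt}+\Lambda h^\sharp=\mathcal F,\qquad \varpi^\sharp_t+\mathcal U\cdot\nabla\varpi^\sharp=0.$$

We now choose the constants. Set $L_2=2\|\varpi(0)\|_{C^{1/2}}$. Take $\Gamma_2$ from Lemma 5(c), for states with

$$\mathcal B_2\le2(1+\mathcal B_2(0)),\qquad \|\varpi\|_{C^{1/2}}\le L_2,\qquad h\ge\tfrac12\min h_0.$$

Choose $T$ so small that, for all these states,

$$e^{2\Gamma_2T}\le2,\qquad T\|h_t\|_\infty\le\tfrac12\min h_0,\qquad e^{T\|\nabla\mathcal U\|_{L^\infty}}\le2.$$

This $T$ has the stated dependence, and every pair in $\mathcal C$ stays among these states.

For $s>2$, the bounds at level $s-\frac13$ determine $\Gamma_s$ through Lemma 5(c). They also determine $L_s\ge\|\varpi(0)\|_{C^{s-3/2}}$ through (4.10). The set $\mathcal C$ is nonempty, since it contains the free evolution of the beam paired with $\varpi\equiv\varpi(0)$.

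By (4.5),

$$\mathcal B_s^\sharp(t)\le\mathcal B_s(0)+\int_0^t2\Gamma_s(1+\mathcal B_s(0))e^{2\Gamma_st'}dt'\le(1+\mathcal B_s(0))e^{2\Gamma_st}.$$

The bounds for $\varpi^\sharp$ hold by the choice of $T$ and $L_s$. So the map preserves $\mathcal C$.

The map is continuous. Indeed, in the variables $(x,\xi)$ it is built from uniquely solvable linear elliptic and evolution problems, whose solutions depend continuously in $C^\infty$ on the coefficients and data. The time derivatives of $h^\sharp,h^\sharp_t,\varpi^\sharp$ are bounded in every spatial $C^k$ norm, so the image is relatively compact. The Schauder–Tychonoff theorem gives a fixed point. Differentiating (4.4), (4.9) and the elliptic problems repeatedly shows that it is smooth in time.

At the fixed point, $u_t+u\cdot\nabla u$ is curl-free by (4.9). Its circulation along the bottom vanishes because $\kappa$ is constant. Hence it equals $-\nabla p$ for a periodic $p$, which we normalize by $\langle P\rangle=0$. This $p$ satisfies (4.1), so $P=F-Kh_{tt}$. Then (4.3) is exactly the beam equation.

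*Uniqueness.* Take two smooth solutions with the same datum, and mark the second by tildes. Put $\Phi(x,y)=(x,y\tilde h/h)$ and

$$\eta=h-\tilde h,\qquad \delta u=u-\tilde u\circ\Phi,\qquad \delta\omega=\omega-\tilde\omega\circ\Phi,\qquad \delta p=p-\tilde p\circ\Phi.$$

Let

$$e=|\eta|+|\eta_x|+|\eta_{xx}|+|\eta_t|+|\eta_{tx}|,\qquad
\mathcal D=\|\eta_t+i\Lambda^{1/2}\eta\|_{H^1}+\|\delta\omega\|_{L^2(\Omega_h)}.$$

Constants may now depend on both solutions.

The chain rule gives $\operatorname{div}\delta u=O(e)$ and $\operatorname{curl}\delta u=\delta\omega+O(e)$. On the top, $\delta u\cdot N=\eta_t+\tilde V\eta_x$. On the bottom, $\delta u$ is tangent and has zero circulation. The div–curl estimate yields $\|\delta u\|_{H^1(\Omega_h)}\le C\mathcal D$.

Subtracting the two problems (4.1) gives

$$\Delta\delta p=O(e+|\nabla\delta u|),\qquad \partial_y\delta p|_{y=0}=0,\qquad N\cdot\nabla\delta p=-\eta_{tt}+O(e+|\delta u|).$$

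Thus $(1+\rho K)\eta_{tt}+\eta_{xxxx}=G$ with $\|G\|_{H^1}\le C\mathcal D$. By (3.7), $\|\eta_{tt}+\Lambda\eta\|_{H^1}\le C\mathcal D$.

Also $(\partial_t+u\cdot\nabla)\delta\omega=O(e+|\delta u|)$. Hence $\mathcal D(t)\le C\int_0^t\mathcal D$, and $\mathcal D\equiv0$. ∎

## 6. Proof of Theorem 1

Suppose $T_*<\infty$. By conservation of energy, $h$ is bounded in $H^2$ and Lipschitz in time with values in $L^2$. By interpolation it has a $C^1$ limit at $T_*$.

Assume for contradiction that this limit is positive. Then (3.1) holds on $[0,T_*)$ with a single $M$. The norms $\|h_t\|_2$ and $\|\omega\|_{L^\infty}$ are bounded as well. We bound $\mathcal N_2$ in four steps.

**Step 1: the Strichartz estimate.** Let $U=\partial_x(h_t+i\Lambda^{1/2}h)$. The symbol of $-\partial_x^2\Lambda^{-1/2}$ differs from $1$ by a square-summable sequence, so $S\le C(1+\|U\|_4)$. The symbol of $\Lambda^{1/2}-A$ is bounded. By (4.4) and Lemma 5(a),

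$$
\|U_t-iAU\|_{4/3}\le\|\partial_x\mathcal F\|_{4/3}+C\|U\|_2\le C(1+\|U\|_4).
$$

On any interval $[t_0,t_0+\tau]\subset[0,T_*)$ with $\tau\le1$, estimate (2.1) and Hölder's inequality in time give

$$
\|U\|_{L^\infty_tL^2_x}+\|U\|_{L^4_{t,x}}\le C\big(1+\|U(t_0)\|_2\big)+C\tau^{1/2}\|U\|_{L^4_{t,x}}.
$$

The constant is independent of $t_0$ and of all higher norms. So the last term can be absorbed whenever $\tau\le\tau_0$, for a fixed $\tau_0>0$. Finitely many iterations give

$$\sup_{t<T_*}\|h\|_{H^3}+\int_0^{T_*}S^4\,dt<\infty.$$

**Step 2: more regularity for the beam.** Since $r(5/3)=3$, the constant $C_{5/3}$ is now uniformly bounded. Lemma 5(b), (4.5) and Gronwall's inequality bound $\mathcal B_{5/3}$ on $[0,T_*)$. Hence $h_t$ is bounded in $C^{7/6}$, and by (4.7) so is $v$.

**Step 3: Hölder continuity of the vorticity.** The domains satisfy a uniform cone condition. For $0<\epsilon\le1$ and $q\ge2$ we therefore have, on $\Omega_h$,

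$$\|\nabla w\|_{L^\infty}\le C\big(\epsilon^{1/6}\|\nabla w\|_{C^{1/6}}+\epsilon^{-2/q}\|\nabla w\|_{L^q}\big).$$

Put $\mu=3+\|\varpi\|_{C^{1/6}}$, $\epsilon=\mu^{-6}$ and $q=6\log\mu$. Then (4.7) gives $\|\nabla w\|_{L^\infty}\le C\log\mu$. With Steps 1 and 2, this yields $\|\nabla\mathcal U\|_{L^\infty}\le C\log\mu$.

The Lipschitz estimate for the flow of (4.9) now gives

$$\log\mu(t)\le\log\mu(0)+C\int_0^t\log\mu.$$

So $\mu$ is bounded, and therefore so is $\mathcal N_{5/3}$.

**Step 4: continuation.** Lemma 5(c), (4.5) and (4.10), all with $s=2$, bound $\mathcal N_2$ on $[0,T_*)$. Proposition 6, applied at a time close to $T_*$, extends the solution past $T_*$. This contradicts maximality. ∎

## 7. Proof of Theorem 2

Put $\eta=h-\bar h$. Since $\sum_{n\ne0}n^{-4}=\pi^4/45$, Cauchy–Schwarz for the Fourier series gives

$$
\|\eta\|_\infty^2\le\frac{\pi^3}{90}\|h_{xx}\|_2^2\le\bar h^2\frac E{E_*}.\tag{7.1}
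$$

In particular $h\le\ell$. No constant in this section depends on $\min h$.

Define

$$
\Psi=\int_0^yu_1\,dy',\qquad q=\Psi|_{y=h},\qquad u_b=u_1|_{y=0},\qquad \theta=V+Bh_x.
$$

Then $u=(\Psi_y,-\Psi_x)$, $-\Delta\Psi=\omega$, $h_t=-q_x$ and $\theta=N\cdot\nabla\Psi$. For any smooth $\chi$, Green's formula reads

$$
\int\chi|_{y=h}\,\theta\,dx=\int\chi|_{y=0}\,u_b\,dx+\iint(\nabla\chi\cdot\nabla\Psi-\chi\omega).\tag{7.2}
$$

**Bernoulli's law on the beam.** Let $D_t=\partial_t+V\partial_x$. On the top, $D_tV=-p_x$, $D_tB=-p_y$ and $D_th_x=B_x-V_xh_x$. Thus $D_t\theta=-P_x+BB_x-BV_xh_x$. This can be written as

$$
\theta_t+(P+J)_x=0,\qquad J=\tfrac12(V^2-B^2)+VBh_x.\tag{7.3}
$$

Irrotationality is not needed here.

The vector field $\mathbf J=(-u_1u_2,\frac12(u_1^2-u_2^2))$ satisfies $\operatorname{div}\mathbf J=-u_1\omega$, and $\mathbf J\cdot N=J$ on the top. Applying the divergence theorem to $(y-\bar h)\mathbf J$ gives

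$$
\int\eta J=\iint\Big(\tfrac12(u_1^2-u_2^2)-(y-\bar h)u_1\omega\Big)-\frac{\bar h}2\int u_b^2.\tag{7.4}
$$

**The virial identity.** Let $\Xi=\partial^{-1}\eta$, so that $\Xi_t=-q^\circ$. Define

$$I(t)=\int\eta h_t-\rho\int\Xi\,\theta.$$

Differentiate, using the beam equation and (7.3). The two pressure terms cancel, and

$$I'=\int h_t^2-\int h_{xx}^2+\rho\int q^\circ\theta-\rho\int\eta J.$$

Taking $\chi=\Psi$ and $\chi=1$ in (7.2) gives

$$\int q\theta=\iint(|u|^2-\Psi\omega),\qquad \langle\theta\rangle=\kappa-\frac1{2\pi}\iint\omega.$$

Also $\int q=\iint u_1$. Insert these identities and (7.4), and eliminate $\int h_{xx}^2$ using the energy. The result is

$$
I'=2\int h_t^2-2E+\rho\iint\Big(\tfrac32u_1^2+\tfrac52u_2^2-\kappa u_1\Big)+\frac{\rho\bar h}2\int u_b^2+\rho\mathcal R,\tag{7.5}
$$

where

$$\mathcal R=\iint\big((y-\bar h)u_1-\Psi\big)\omega+\frac1{2\pi}\iint\omega\iint u_1.$$

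We have $|y-\bar h|\le\ell$, $\|\Psi\|_{L^2(\Omega_h)}\le\ell\|u\|_{L^2(\Omega_h)}$ and $|\Omega_h|=2\pi\bar h\le2\pi\ell$. Therefore

$$\rho|\mathcal R|\le3\rho\ell\|u\|_{L^2(\Omega_h)}\|\omega\|_{L^2(\Omega_h)}\le3\ell\sqrt{2\rho E}\,\|\omega_0\|_{L^2}.$$

Moreover, $\frac32u_1^2-\kappa u_1\ge-\kappa^2/6$ and $\int u_b^2=2\pi\kappa^2+\|u_b-\kappa\|_2^2$. Let $\gamma>0$ be the right side of (1.2) minus its left side. Then (7.5) gives

$$I'\ge\gamma+\frac{\rho\bar h}2\|u_b-\kappa\|_2^2.\tag{7.6}$$

**Conclusion.** Take $\chi=\Xi(x)$ in (7.2). Since $\langle\Xi\rangle=0$,

$$\int\Xi\,\theta=\int\Xi\,(u_b-\kappa)-\iint(\eta u_2+\Xi\omega).$$

Hence $|I|\le C(1+\|u_b-\kappa\|_2)$, where $C$ depends only on conserved quantities. Combined with (7.6), this gives

$$I'\ge c(1+I^2)$$

for a constant $c>0$. Thus $(\arctan I)'\ge c$, and $T_*\le\pi/c$. By Theorem 1, the beam touches the bottom at time $T_*$. ∎

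## 8. Proof of Theorem 3

Part (a) follows from (7.1) and Theorem 1.

For (b), take any smooth $h_0>0$ with mean $\bar h$, and let $h_{\rm harm}=\langle1/h_0\rangle^{-1}$ be its harmonic mean. Let $u_0$ be the divergence-free, curl-free field that is tangent to both boundaries and has bottom mean $\kappa$. The beam then starts at rest.

The field $u^*=(\kappa h_{\rm harm}/h_0(x),0)$ is curl-free and has the same circulation as $u_0$. So $u^*-u_0$ is the gradient of a periodic function, and it is orthogonal to $u_0$ in $L^2(\Omega_{h_0})$. Therefore

$$
2E\le\|h_0''\|_2^2+\rho\iint|u^*|^2=\|h_0''\|_2^2+2\pi\rho\kappa^2h_{\rm harm}.\tag{8.1}
$$

In particular, (1.2) holds whenever

$$\|h_0''\|_2^2<2\pi\rho\kappa^2\big(\tfrac13\bar h-h_{\rm harm}\big).$$

So every profile with $h_{\rm harm}<\bar h/3$ collapses once the circulation is large enough. The example after Theorem 2 has $h_{\rm harm}=7/25$, and this condition becomes $\rho\kappa^2>8.64$.

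Now fix $\varepsilon>0$, and choose $\kappa$ with $\frac{2\pi}3\rho\bar h\kappa^2>2(E_*+\varepsilon)$. Take

$$
h_0^{(j)}(x)=\bar h\Big(1-\frac{90}{\pi^4}\sum_{n=1}^j\frac{\cos nx}{n^4}\Big).
$$

These functions are smooth and positive, have mean $\bar h$, and satisfy

$$\tfrac12\|\partial_x^2h_0^{(j)}\|_2^2=\frac\pi2\Big(\frac{90\bar h}{\pi^4}\Big)^2\sum_{n=1}^j\frac1{n^4}<E_*.$$

As $j\to\infty$, they converge uniformly to a nonnegative $C^1$ function that vanishes at $x=0$. Its reciprocal is not integrable, so Fatou's lemma gives $h^{(j)}_{\rm harm}\to0$.

By (8.1), $E<E_*+\varepsilon$ for large $j$. By the choice of $\kappa$, condition (1.2) then holds, and Theorem 2 gives finite-time contact. ∎
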